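\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Local statistics of $K$-theoretic melting crystals\\
and Gibbs measures of the five-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the local structure of the $K$-theoretic melting crystal of
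Motegi and Sakai for every $\beta>0$. The crystal is a five-vertex model
which is not free-fermionic. We show that it is nevertheless a diagonal
cross-section of a three-dimensional array built from Schur processes by
a local rule. Using this, we prove that its local statistics converge at
every point of the liquid region, and we compute the limit. Every limiting
probability is a sum of determinants divided by an angle. We also show
that, for each corner weight $r>1$, the same construction gives all
ergodic Gibbs measures of the five-vertex model with nondegenerate slope.
\end{abstract}

\section{Introduction}

Plane partitions weighted by their volume form the simplest model of a
melting crystal. Okounkov and Reshetikhin \cite{OR} wrote this model in
terms of Schur polynomials and found what a large crystal looks like near
a given point: the correlations converge to determinants of the incomplete
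beta kernel. The limits exhaust the ergodic Gibbs measures of lozenge
tilings with nondegenerate slope \cite{Sh,KOS}. These formulas rest on free
fermions.

Motegi and Sakai \cite{MS} replaced the Schur polynomials by Grothendieck
polynomials, the wavefunctions of the integrable five-vertex model. They
obtained a crystal with an interaction parameter $\beta$ and computed its
partition function, the $K$-theoretic MacMahon function. For $\beta\ne0$
the free-fermion condition fails, and Gavrilova and Petrov \cite{GP} showed
that even a single slice of such a model is not determinantal. A good deal
is now known about the five-vertex model on the macroscopic scale, notably
its free energy and limit shapes \cite{GKW,KP,BP}. There are also exact
partition functions and boundary correlations \cite{GKWZ,CMMOP}. Local
limits are known for the stochastic six-vertex model \cite{Ag}, where they
are governed by Bernoulli product measures. To our knowledge, neither the
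local limit in the liquid region of an interacting five-vertex model nor
the correlation functions of its Gibbs measures have been determined.

In this paper we solve both problems for $\beta>0$. Theorem~\ref{main} is
the $K$-theoretic counterpart of the theorem of Okounkov and Reshetikhin.
Theorem~\ref{class} describes explicitly the ergodic Gibbs measure of each
nondegenerate slope. Both come from an exact correspondence with free
fermions (Theorem~\ref{cross}). We let an ordinary Schur process evolve by
a local random rule, and we record its $i$th row after $i-1$ steps. The
recorded rows form the $K$-theoretic crystal. Thus the correspondence holds
for the entire probability measure, and not only for wavefunctions.

Several ingredients come from earlier work. A cross-section description of
one slice is due to Gavrilova and Petrov \cite{GP}; it does not give the
joint law of different slices. The local rule is the sequential update of
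Borodin and Ferrari \cite{BF}, which goes back to \cite{DF}, read backwards.
A deterministic relative of it is the uncrowding of set-valued tableaux
\cite{Bu,JNS}. We must observe a determinantal process from a particle with
a prescribed label rather than from a prescribed site. This problem was
treated for the GUE by Tao \cite{Tao}. Our kernels are not Hermitian, and
we use Sheffield's cluster swapping \cite{Sh} instead.

The paper is organized as follows. Section 2 defines the models and states
the results. Section 3 proves the cross-section theorem. Section 4 treats
the asymptotics of the Schur processes, and Section 5 shows that their
local patterns become independent of the height. Section 6 proves the main
theorems, and Section 7 concludes.

\section{Melting crystals and five-vertex Gibbs measures}

Fix $0<q<1$, $\beta>0$ and $N\ge2$. We write a plane partition with base
$N\times N$ as an array $\Pi=(\Pi_{i,c})$ of nonnegative integers, weakly
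decreasing in the row index $i$ and in the column index $c$.

\begin{definition}\cite{MS}
The $K$-theoretic melting crystal is the random plane partition with law
\begin{equation}\label{crystal}
\Prob(\Pi)\propto q^{|\Pi|}\prod_{i=1}^{N-1}\prod_{c=1}^{N}
(1+\beta q^{c-i})^{\one[\Pi_{i,c}>\Pi_{i+1,c}]},
\qquad |\Pi|=\sum_{i,c}\Pi_{i,c}.
\end{equation}
\end{definition}

Up to a constant factor, this is the weight $\Phi(q,\beta;\Pi)q^{|\Pi|}$ of
\cite[Section 6]{MS} with no restriction on the height.

\begin{definition}
Let $b>0$. A \emph{$b$-Gibbs measure} is a law on weakly decreasing arrays
$\Z^2\to\Z$, taken modulo constants, with the following property. Given the
entries outside a finite set, the probability of each admissible filling
of the set is proportional to $\prod(1+b)^{\one[\Pi_{i,c}>\Pi_{i+1,c}]}$,
the product being over the pairs that meet the set. If the law is
translation invariant, its \emph{slope} is
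$\bigl(\E(\Pi_{0,0}-\Pi_{0,1}),\,\E(\Pi_{0,0}-\Pi_{1,0})\bigr)$.
\end{definition}

These are the Gibbs measures of the five-vertex model with corner weight
$r=\sqrt{1+b}$, written in the coordinates of plane partitions.

We now describe the limiting measures. Let $\HH$ be the upper half-plane.
For $b>0$ and $\omega\in\HH$ put
\[
\theta_0=\arg\omega,\qquad\theta_1=-\arg(1-\omega),\qquad
\theta_2=\arg(\omega+b).
\]
Let $\gamma$ be a lattice path with vertices $v=(s,t)$, made of
\emph{horizontal} steps $t\to t+1$ and \emph{vertical} steps $s\to s+1$.
On $\gamma\times\Z$ consider the kernel
\begin{equation}\label{K}
K(v,p;v',p')=\frac1{2\pi\ii}\int_{\bar\omega}^{\omega}
(1-w)^{t'-t}\Bigl(1+\frac bw\Bigr)^{s-s'}w^{p'-p-1}\,dw .
\end{equation}
The path of integration crosses $(-\infty,0)$ if $v$ comes strictly after
$v'$, and $(0,\infty)$ otherwise. We shall see that $K$ defines a
determinantal point process. Its particles on each line $\{v\}\times\Z$ can
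be labelled $\cdots>p_0>p_1>\cdots$ so that along every step $v\to v'$
\begin{equation}\label{steps}
p_i\le p_i'<p_{i-1}\quad\text{(horizontal)},\qquad
p_i-p_i'\in\{0,1\}\quad\text{(vertical)}.
\end{equation}
The labels on the first line determine all the others.

\begin{definition}\label{Pdef}
Let $\gamma$ start at $(0,0)$ and make $n$ horizontal steps followed by $n$
vertical steps.
\begin{enumerate}
\item Condition the process \eqref{K} to have a particle at $((0,0),0)$, an
event of probability $\theta_0/\pi$. Give this particle the label $0$, and
put $\lambda^{(v)}_i=p_i^{(v)}+i$.
\item Fill the square $[0,n]^2$ as follows. Given $\lambda=\lambda^{(s,t)}$
and $\tau=\lambda^{(s+1,t+1)}$, define $\rho=\lambda^{(s+1,t)}$ by
\begin{equation}\label{rule}
\rho_i=\max\{\lambda_i-1,\ \tau_{i+1},\ \min(\lambda_i,\tau_i)-\xi_i\}.
\end{equation}
Here the $\xi_i\in\{0,1\}$ are fresh independent coins with mean $b/(1+b)$.
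\item Put $\Pi_{k,k-t}=\lambda^{(k,t)}_k$ for $0\le k,t\le n$.
\end{enumerate}
We denote by $\mathsf P_{b,\omega}$ the translation invariant law on arrays
modulo constants which has these marginals for all $n$. Its existence is
part of Theorem~\ref{class}.
\end{definition}

To state the limit theorem, let $q=e^{-\eps}$ with $\eps\to0$ and
$\eps N\to\nu\in(0,\infty)$. Write $d_\pm=\max(\pm d,0)$. For $0<x<\nu$,
$|d|<\nu$ and $a\in\mathbb R$, define on $\HH$, with principal logarithms,
\begin{equation}\label{S}
\begin{split}
S(u)={}&-\int_{d_+}^{\nu}\log(1-e^{-\ell}u)\,d\ell
+\int_{d_-}^{\nu}\log(1-e^{-\ell}/u)\,d\ell\\
&-(\nu-x)\log(1+\beta/u)-a\log u .
\end{split}
\end{equation}

\begin{definition}
A point $(x,y)\in(0,\nu)^2$ is \emph{liquid} if there are $h>0$ and
$u_0\in\HH$ such that, with $d=y-x$ and $a=h-\min(x,y)$,
\[
S'(u_0)=0,\qquad \Im S(u_0)=\pi\min(x,y).
\]
\end{definition}

For instance, all points close to an interior point of the sides $x=0$ and
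$y=0$ are liquid. Indeed, for $d\neq0$ the function $uS'(u)+a$ is positive
on $(e^{-d_-},e^{d_+})$ and tends to $+\infty$ at both ends. When $a$ falls
below its minimum, a zero of $S'$ enters $\HH$, and $\Im S$ at this zero
increases from $0$.

\begin{theorem}\label{main}
Let $\beta>0$, let $(x,y)$ be liquid, and let $\eps i\to x$ and
$\eps c\to y$. Then $\eps\Pi_{i,c}\to h$ in probability, and the array
\[
(\Pi_{i+i',c+c'}-\Pi_{i,c})_{i',c'\in\Z}
\]
converges in finite-dimensional distributions to $\mathsf P_{b,\omega}$,
where $b=\beta e^{x-y}$ and $\omega=u_0e^{x-y}$.
\end{theorem}

\begin{theorem}\label{class}
For all $b>0$ and $\omega\in\HH$, the measure $\mathsf P_{b,\omega}$ exists
and is an ergodic $b$-Gibbs measure of slope
\begin{equation}\label{slope}
\Bigl(\frac{\theta_1}{\theta_0},\ \frac{\pi-\theta_1-\theta_2}{\theta_0}\Bigr).
\end{equation}
Every ergodic $b$-Gibbs measure with slope in $(0,\infty)^2$ is of this
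form.
\end{theorem}

By Definition~\ref{Pdef}, the probability of any finite pattern is
$\pi/\theta_0$ times a convergent sum of minors of $K$, with coefficients
coming from the coins.

\begin{example}
Let $v_0=(0,0)$, $v_1=(0,1)$ and $v_2=(1,1)$. We have
$\Pi_{0,-1}=\Pi_{0,0}$ exactly when there is a particle at $(v_1,0)$. A
$2\times2$ minor of \eqref{K} gives
\[
\mathsf P_{b,\omega}(\Pi_{0,-1}=\Pi_{0,0})
=\frac{\theta_0^2+(\pi-\theta_0-\theta_1)(\theta_0-\Im\omega)}{\pi\theta_0}.
\]
We have $\Pi_{1,0}=\Pi_{0,0}$ exactly when a particle goes from $(v_1,-1)$
to $(v_2,-1)$. Such a move is a dimer of a rail yard graph, and dimers are
determinantal with the same integrals \cite{BBCCR}. The relevant minor has
rows $(v_0,0),(v_1,-1)$ and columns $(v_0,0),(v_2,-1)$, and it gives
\[
\mathsf P_{b,\omega}(\Pi_{1,0}=\Pi_{0,0})
=\frac{b\theta_0\theta_2-\theta_0\theta_1+(1+b)\theta_1\theta_2}{\pi b\,\theta_0}.
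\]
\end{example}

We shall use the following known facts.

\begin{theorem}\label{known}
{\rm(a) \cite[Theorems 6.3.1 and 9.1.1]{Sh}} Consider an integer-valued
gradient model on $\Z^2$ with translation invariant convex
nearest-neighbour potentials that tend to $+\infty$ at $\pm\infty$. Each
slope in the interior of the domain of the surface tension is the slope of
exactly one ergodic gradient Gibbs measure of finite specific free energy.
This measure is tail trivial. The same holds for lozenge tilings.

{\rm(b) \cite{OR,KOS}} For a horizontal line $\gamma$, the process
\eqref{K} is the ergodic Gibbs measure on lozenge tilings whose three
densities are the angles of the triangle $(0,1,\omega)$ divided by $\pi$.
\end{theorem}

For a vertical line $\gamma$, shear the lattice, substitute $w\to-bw$ and
exchange particles and holes. This reduces \eqref{K} to case (b), with the
triangle $(-b,0,\omega)$.

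\section{Growth diagrams and the cross-section theorem}

Consider the vertices $(s,j)$ with $0\le s\le N-1$ and $-N\le j\le N$.
Horizontal edges go from $(s,j)$ to $(s,j-1)$, and vertical edges from
$(s,j)$ to $(s+1,j)$. A \emph{staircase} is a directed path from $(0,N)$ to
$(N-1,-N)$.

A \emph{state} at $(s,j)$ is a weakly decreasing sequence
$\lambda=(\lambda_i)_{i\ge1}$ such that $\lambda_i=\infty$ for $i\le-j$ and
the remaining entries form a partition. We put $\lambda_0=\infty$. Infinite
entries are omitted from all sums and exponents; in particular $|\lambda|$
is the sum of the finite entries. A horizontal edge leaving $(s,j)$ and a
vertical edge have the weights
\begin{align*}
W(\lambda,\mu)&=z^{|\mu|-|\lambda|}\,
\one[\lambda_i\le\mu_i\le\lambda_{i-1}\text{ for all }i],\qquad z=q^j,\\
V(\lambda,\rho)&=\beta^{|\lambda|-|\rho|}\,
\one[\lambda_i-\rho_i\in\{0,1\}\text{ for all finite entries}].
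\end{align*}
In terms of the underlying partitions, $W$ adds a horizontal strip if
$j\ge1$ and removes one if $j\le0$, while $V$ removes a vertical strip. The
\emph{Schur process} on a staircase is the law proportional to the product
of its edge weights, with the empty partition at both ends.

We write $W^{\ge k}$ and $V^{\ge k}$ for the same weights restricted to the
rows $i\ge k$. In particular the condition $\mu_k\le\lambda_{k-1}$ is
dropped from $W^{\ge k}$. In the next lemma $\lambda,\mu,\rho,\tau$ are
states at $(s,j)$, $(s,j-1)$, $(s+1,j)$, $(s+1,j-1)$.

\begin{lemma}\label{square}
Let $k\ge0$. Fix $\lambda_i$ for $i\ge k$, $\tau_i$ for $i>k$, and $\mu_k$.
Then
\begin{equation}\label{comm}
\sum_{(\mu_i)_{i>k}}W^{\ge k}(\lambda,\mu)V^{\ge k+1}(\mu,\tau)
=w_k\sum_{(\rho_i)_{i>k}}V^{\ge k+1}(\lambda,\rho)W^{\ge k+1}(\rho,\tau),
\end{equation}
where
\[
w_k=z^{\mu_k-\lambda_k}(1+\beta z)^{\one[\tau_{k+1}<\lambda_k]}\,
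\one[\tau_{k+1}\le\lambda_k\le\mu_k].
\]
After normalization, the summand on the right is the law of \eqref{rule}
with coins of mean $\beta z/(1+\beta z)$.
\end{lemma}

\begin{proof}
Suppose first that $\tau_{k+1}$ is finite. For $i>k$ the only constraints
on the summation variables are
\begin{gather*}
\max(\lambda_i,\tau_i)\le\mu_i\le\min(\lambda_{i-1},\tau_i+1),\\
\max(\lambda_i-1,\tau_{i+1})\le\rho_i\le\min(\lambda_i,\tau_i).
\end{gather*}
Both sides of \eqref{comm} vanish unless $\lambda_k\le\mu_k$ and
$\lambda_i-1\le\tau_i\le\lambda_{i-1}$ for all $i>k$, so assume this. Each
variable then has one or two values. The smallest $\mu_i$ and the largest
$\rho_i$ have the same weight
$z^{(\tau_i-\lambda_i)_+}\beta^{(\lambda_i-\tau_i)_+}$. A second value, if
present, has $\beta z$ times this weight. This proves the last assertion.

Put $R_i=\one[\tau_{i+1}<\lambda_i]$. If $\lambda_i\le\tau_i$, then $\mu_i$
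has $1+R_{i-1}$ values and $\rho_i$ has $1+R_i$ values. If
$\lambda_i>\tau_i$, both have one value, and $R_{i-1}=R_i=1$. Hence the
number of two-valued $\mu_i$ exceeds the number of two-valued $\rho_i$ by
\[
\sum_{i>k}(R_{i-1}-R_i)=R_k,
\]
since $R_i=0$ for large $i$. This proves \eqref{comm}.

If $\tau_{k+1}=\infty$, then $k<m:=1-j$ and $w_k=1$. Apply the first case
with $m$ in place of $k$. The factor $w_m$ is exactly the sum of
$\beta^{\lambda_m-\rho_m}z^{-\rho_m}$ over
$\max(\lambda_m-1,\tau_{m+1})\le\rho_m\le\lambda_m$, which gives both
assertions.
\end{proof}

\begin{definition}
Sample the Schur process on the staircase through $(0,-N)$. Fill in all
other vertices by \eqref{rule}, using independent coins of mean
$\beta q^j/(1+\beta q^j)$ for the vertex $(s+1,j)$. We call the resulting
array $(\lambda^{(s,j)})$ the \emph{growth diagram}.
\end{definition}

For $k=0$ the factor $w_0$ is constant: it is $1+\beta z$ if $j\ge1$ and $1$
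otherwise. Hence moving a staircase across one square carries a Schur
process to a Schur process. It follows that \emph{the growth diagram
restricted to any staircase is the Schur process on that staircase}. The
coins of the squares not yet crossed are independent of this restriction.

\begin{theorem}\label{cross}
The array $\Pi_{i,c}=\lambda_i^{(i-1,\,c-i)}$, $1\le i,c\le N$, has the law
\eqref{crystal}.
\end{theorem}

\begin{proof}
At the vertex $(s,j)$, call the entries with $i\ge s+1$ \emph{lower}, and
the entry with $i=s+1$ \emph{diagonal}. By \eqref{rule}, the lower entries
of $\rho$ depend only on lower entries of $\lambda$ and $\tau$ and on the
coins. Define the lower weight of a staircase by using $W^{\ge s+1}$ and
$V^{\ge s+2}$ on the edges leaving $(s,j)$. On the initial staircase every
finite entry is lower, so the lower weight is the full weight.

Move the staircase one square at a time. We claim that the joint law of the
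lower entries on the current staircase and the diagonal entries already
passed is proportional to
\[
(\text{lower weight of the staircase})\times
\prod_{\text{squares crossed}}w_{s+1}.
\]
When a square is crossed, we keep the diagonal entry $\mu_{s+1}$, sum over
the other lower entries of $\mu$, and sample $\rho$. The entries summed
over occur only in the two edge weights on the left of \eqref{comm}. So the
claim propagates by Lemma~\ref{square} with $k=s+1$.

The final staircase passes through $(N-1,N)$. Its vertical edges carry the
empty partition. Along its horizontal edges the rows $i>N$ are
nondecreasing and end at zero, so they vanish. Thus only diagonal entries
remain.

Extend the notation $\Pi_{i,c}$ to all diagonal entries. In $w_k$ we have
\[
\lambda_k=\Pi_{k,c},\qquad\mu_k=\Pi_{k,c-1},\qquad\tau_{k+1}=\Pi_{k+1,c},
\qquad c=k+j.
\]
The indicators in the $w_k$ and in the weight of row $N$ say that $\Pi$ is
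weakly decreasing. The entries with $c\le0$ are infinite. Those with $c>N$
vanish, because $\Pi_{i,N+i}=0$. The powers of $1+\beta z$ give the product
in \eqref{crystal}. Finally, if $n_j=\sum_i\Pi_{i,i+j}$, the powers of $z$
give $q^{\sum_jj(n_{j-1}-n_j)}=q^{|\Pi|}$.
\end{proof}

The other diagonal cross-sections satisfy the same local rules.

\begin{proposition}\label{shift}
Fix $m\in\Z$ and put $\Pi_{i,i+j}=\lambda_i^{(i-1+m,\,j)}$. Take a rectangle
of vertices on which these entries are defined and finite. Given the
entries on its boundary, the interior entries have a law proportional to
the factors of \eqref{crystal} that involve them.
\end{proposition}

\begin{proof}
Condition on the states at the first and last corners of the rectangle, and
define lower and diagonal entries with respect to the new cross-section.
The weight of the boundary path that begins with the horizontal steps is
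its lower weight times a remaining factor. This factor involves the lower
entries only through the diagonal ones. Sum it over the entries that are
not lower, and cross the rectangle as in the preceding proof. We obtain the
product of the $w_k$ times a function of the diagonal entries on the
boundary.
\end{proof}

\section{The Schur processes in the bulk}

Place particles at $p_i=\lambda_i-i$ for the finite entries of each state.
Then the edge conditions become \eqref{steps}. For $v=(s,j)$ put
\[
F_v(u)=u^{-j_-}\Bigl(1+\frac\beta u\Bigr)^{-(N-1-s)}
\frac{\prod_{l=j_-}^{N-1}(1-q^l/u)}{\prod_{l=j_++1}^{N}(1-q^lu)} .
\]
By \cite[Theorem 1]{OR} and \cite[Theorem 2.2]{BR}, the particles on any
staircase form a determinantal process with kernel
\begin{equation}\label{KN}
\begin{split}
K_N(v,p;v',p')={}&\frac1{(2\pi\ii)^2}\oint\!\!\oint
\frac{F_v(u)}{F_{v'}(w)}\frac{w^{p'}}{u^{p+1}}\frac{du\,dw}{u-w}\\
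&-\frac{\one[v\text{ strictly after }v']}{2\pi\ii}
\oint\frac{F_v(w)}{F_{v'}(w)}w^{p'-p-1}dw .
\end{split}
\end{equation}
The contours are simple loops around $[-\beta,1]$ which cross the positive
axis in $(1,q^{-1})$, with $w$ inside $u$. For $\beta<1$ they are circles.
The general case follows by analytic continuation, since the correlation
functions are rational in $\beta$.

Define the height function
\[
H(v,p)=\#\{i\ge1:\lambda_i^{(v)}-i\ge p\},
\]
in which infinite entries are counted. Put $g(u)=F_v(u)u^{-p}$. Summing the
diagonal of \eqref{KN} and integrating by parts in $u$, we get
\begin{equation}\label{mean}
\E H(v,p)=j_-+\frac1{(2\pi\ii)^2}\oint\!\!\oint
\frac{g'(u)}{g(w)}\frac{du\,dw}{u-w}.
\end{equation}

From now on we consider a site $(v,p)$, $v=(s,j)$, in the regime
\begin{equation}\label{regime}
\eps s\to x\in(0,\nu),\qquad\eps j\to d\in(-\nu,\nu),\qquad
\eps p\to a-d_- .
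\end{equation}
Then $\eps\log g\to S$ locally uniformly on $\HH$. Suppose that $S'(u_0)=0$
for some $u_0\in\HH$, and put $\kappa=\Im S(u_0)/\pi$. We call $u_0$
\emph{regular} if
\[
0<\kappa<\nu-|d|\qquad\text{and}\qquad a+\kappa>0.
\]
The critical point attached to a liquid point is regular.

\begin{lemma}\label{contours}
If $d\ge0$, every critical point in $\HH$ is regular. A regular critical
point $u_0$ is simple. There are loops $C_-$ and $C_+$ through $u_0$,
symmetric under conjugation, with the following properties.
\begin{enumerate}
\item Away from $u_0$ and $\bar u_0$, we have $\Re S<\Re S(u_0)$ on $C_-$
and $\Re S>\Re S(u_0)$ on $C_+$.
\item $C_-$ meets the real axis at $e^{-\kappa-d_-}$ and at a point of
$(-\infty,-\beta)$.
\item $C_+$ meets it at $e^{\kappa+d_+}$ and at a point of $[-\beta,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Im S/\pi$ is bounded and harmonic on $\HH$. Its boundary
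values are
\[
\begin{array}{c|ccccc}
u&(-\infty,-\beta)&(-\beta,0)&(0,e^{-\nu})&[e^{-d_-},e^{d_+}]&(e^\nu,\infty)\\
\hline
\Im S/\pi&-a&\nu-x-a&\nu-d_-&0&\nu-d_+
\end{array}
\]
and on the two remaining intervals they interpolate linearly in $\log u$.
Let $U=\Im S/\pi-\kappa$. By the maximum principle, each component of
$\{U\ne0\}$ borders a boundary arc on which $U$ has the same sign. For the
same reason, the four or more sectors around $u_0$ lie in distinct
components. So the boundary has at least two positive and two negative
arcs.

If $\kappa\le0$ or $a+\kappa\le0$, the table shows at most one negative
arc. If $\kappa\ge\nu-d_+$, it shows at most one positive arc. This proves
the first assertion.

If $u_0$ is regular, there are exactly two arcs of each sign. The sign
changes within $[-\beta,0]$, at $e^{-\kappa-d_-}$, at $e^{\kappa+d_+}$ and
at $\infty$. Hence there are exactly four sectors, $u_0$ is simple, and the
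zero set of $U$ consists of four curves from $u_0$ to these four places. By
the Cauchy--Riemann equations, $\Re S$ increases strictly along the first
and third curves and decreases strictly along the other two.

Now $\Re S$ extends continuously to the real axis, except at $-\beta$ and
$0$. It tends to $+\infty$ at $-\beta$ and to $-\infty$ at $\infty$. If the
first curve approaches $0$, then $\nu-x-a\le\kappa<\nu-d_-$, so $\Re S$
tends to $+\infty$ at $0$. We may therefore cut the curves near their ends
and join them to the required real points without violating the
inequalities. Near $\infty$ we use a large circular arc, and near $0$ a
small one. Reflection in the real axis completes the loops.
\end{proof}

\begin{proposition}\label{bulk}
In the regime \eqref{regime}, let $u_0$ be a regular critical point. Then
\[
\eps\,\E H(v,p)\to\kappa+d_- .
\]
On any staircase through $v$ whose shape near $v$ is fixed, the particle
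process around $(v,p)$ converges to the determinantal process \eqref{K}
with $b=\beta e^{-d}$ and $\omega=u_0e^{-d}$.
\end{proposition}

\begin{proof}
In \eqref{KN}, take both sites at bounded distance from $(v,p)$. The
function $\eps\log g$ has a simple critical point $u_\eps\to u_0$. Near
$u_0$ and $\bar u_0$, modify $C_-$ and $C_+$ so that they follow its curves
of steepest descent and ascent. Move the $u$-contour to $C_-$ and the
$w$-contour to $C_+$. The only pole crossed is $u=w$. It contributes
\begin{equation}\label{res}
\frac1{2\pi\ii}\int_{\bar u_\eps}^{u_\eps}
\frac{F_v(w)}{F_{v'}(w)}w^{p'-p-1}dw
\end{equation}
along a path through $(1,q^{-1})$.

The remaining double integral tends to zero. Indeed, the contours cross
transversally, and the integrand has Gaussian decay on the scale
$\sqrt\eps$ near the crossings. These neighbourhoods contribute
$O(\sqrt\eps)$. Elsewhere we use Lemma~\ref{contours} together with the
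uniform bounds
\[
\limsup\eps\log|g|\le\Re S\ \text{ near }C_-,\qquad
\liminf\eps\log|g|\ge\Re S\ \text{ near }C_+ .
\]
These bounds also hold at the real points of the contours. There $C_-$
meets only zeros of $g$ and $C_+$ meets only poles, so it suffices to
truncate the logarithms in the Riemann sums. Hence the rest of the integral
is exponentially small.

A vertical step multiplies $F$ by $1+\beta/w$. A horizontal step multiplies
it by $(1-q^jw)^{-1}$, times the constant $-q^j$ if $j\le0$. Such constants
do not affect determinants. If $v$ is not after $v'$, the integrand of
\eqref{res} has no pole on the positive axis. Otherwise the second term of
\eqref{KN} turns the path into one crossing the negative axis, where there
is then no pole. Rescaling $w$ by $e^{-d}$ gives \eqref{K} in the limit, up
to conjugation.

The same deformation applies to \eqref{mean}, with $g'$ bounded by Cauchy's
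estimate. The residue is $\pi^{-1}\Im\log g(u_\eps)=(\kappa+o(1))/\eps$, and
the double integral is $O(\eps^{-1/2})$.
\end{proof}

On each line the limit is the discrete sine process of density
$\theta_0/\pi\in(0,1)$. It has infinitely many particles and holes in both
directions. By \eqref{steps}, labels are matched across a horizontal step
by inspecting the nearest particle, and across a vertical step by
inspecting the nearest hole. Thus the increments of $H$ are almost surely
determined by finite windows, and they converge in law as well.

\section{Local patterns and the height}

Fix a staircase $\gamma$. Make $\gamma\times\Z$ into a graph by joining
$(v,p)$ to $(v,p+1)$ and, for each step $v\to v'$, joining $(v',p)$ to
$(v,p)$ and $(v,p+1)$. The conditions \eqref{steps} say exactly that the
increment of $H$ along each edge lies in a prescribed set of two
consecutive integers. So the difference of two height functions changes by
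at most $1$ along an edge.

The weight of $H$ is the exponential of a linear function of $H$. Its
values are fixed on the two end lines and for all large $|p|$; we call
these sites the boundary.

Let $\Lambda$ be a finite connected set of diameter $D$ which contains a
site $o$ and avoids the end lines. The \emph{pattern} of $H$ is the function
$f=(H-H(o))|_\Lambda$. Write
\[
Z_f(k)=\Prob(\text{pattern }f,\ H(o)=k),\qquad Z(k)=\Prob(H(o)=k).
\]

\begin{lemma}\label{swap}
If $k'\ge k+D$, then for all patterns $f$ and $f'$
\[
Z_f(k)\,Z_{f'}(k'+1)\le Z_f(k+1)\,Z_{f'}(k').
\]
In particular, $Z$ is log-concave and its support is an interval.
\end{lemma}

\begin{proof}
Let $H,H'$ contribute to the left side. Then $H'>H$ on $\Lambda$. Let $C$
be the component of $\{H'\le H\}$ containing the boundary. Put
\[
(H_1,H_2)=(H',H)\ \text{ on }C,\qquad
(H_1,H_2)=(H+1,H'-1)\ \text{ off }C .
\]
At sites adjacent to $C$ we have $H'=H+1$, so the two formulas agree there.
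Hence $H_1$ and $H_2$ are height functions, and they contribute to the
right side. The weight is preserved, since $H_1+H_2=H+H'$. The map is
injective, since $C$ is the component of $\{H_1\le H_2\}$ containing the
boundary. For the last assertion take $\Lambda=\{o\}$.
\end{proof}

\begin{proposition}\label{decouple}
Fix $D$ and $\delta>0$. Consider a sequence of models with
$\Var H(o)\to\infty$, and heights $k$ with $\Prob(H(o)\ge k)\ge\delta$ and
$\Prob(H(o)\le k)\ge\delta$. Then the total variation distance between the
law of the pattern and its conditional law given $H(o)=k$ tends to zero.
\end{proposition}

\begin{proof}
Since $Z$ is log-concave and its variance diverges,
$\eta=\max_lZ(l)\to0$. Suppose that $Z(l+1)<(1-\theta)Z(l)$ for some $l$
with $|l-k|\le D$. Log-concavity then gives
$\Prob(H(o)\ge k)\le\eta/\theta+D\eta$, which is eventually false for any
fixed $\theta>0$. The lower tail gives the opposite bound. Hence
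$Z(k\pm D)/Z(k)\to1$.

Summing Lemma~\ref{swap} over one of the two patterns shows that
$Z_f(l)/Z(l+D)$ is nondecreasing in $l$ and that $Z_f(l)/Z(l-D)$ is
nonincreasing. Use the first fact for $l\ge k$ and the second for $l<k$:
\begin{align*}
\sum_lZ_f(l)&\ge Z_f(k)\left(\frac{\Prob(H(o)\ge k+D)}{Z(k+D)}
+\frac{\Prob(H(o)<k-D)}{Z(k-D)}\right)\\
&=(1-o(1))\frac{Z_f(k)}{Z(k)} .
\end{align*}
This holds uniformly in $f$. Both $\sum_lZ_f(l)$ and $Z_f(k)/Z(k)$ are
probability distributions in $f$, so the assertion follows.
\end{proof}

\begin{lemma}\label{variance}
For every site $o$ we have $\Var H(o)\le3N$. Under the hypotheses of
Proposition~\ref{bulk}, $\Var H(v,p)\to\infty$.
\end{lemma}

\begin{proof}
The upper bound is the martingale argument of \cite{CEP}. Reveal the
heights along $\gamma$ at fixed $p$, from the first vertex to $o$. There are
fewer than $3N$ steps, and each new height has at most two possible values.
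Let $H$ and $H'$ be independent samples conditioned on the smaller and the
larger value.

The difference $H'-H$ has constant sign on each component of $\{H\ne H'\}$.
It is positive on components that meet the revealed sites. On any other
component, exchanging $H$ and $H'$ preserves the measure. Hence
$\E H(o)\le\E H'(o)$. The same argument for $H+1$ and $H'$ gives
$\E H'(o)\le\E H(o)+1$. So the martingale increments are bounded by $1$.

For the second assertion, choose a staircase that is horizontal near $v$;
this does not affect the law of $H(v,p)$. Let $\Lambda_R$ be the box of
radius $R$ around $o=(v,p)$. Given the heights outside $\Lambda_R$, the law
inside is proportional to $q^{\sum H}$, and $q\to1$. By
Proposition~\ref{bulk},
\[
\liminf\Var H(o)\ge\sigma(R):=
\E\Var\bigl(H(o)\mid H\text{ outside }\Lambda_R\bigr),
\]
where the right side refers to the limiting lozenge measure.

Suppose that $\sigma(R)\le M$ for all $R$. Let $Y_n=H(v,p)-H(v,p+n)$. By
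translation invariance,
\[
\E\Var(Y_n\mid H\text{ outside }\Lambda_R)\le2\sigma(R)+2\sigma(R+n)\le4M .
\]
Let $R\to\infty$. Tail triviality (Theorem~\ref{known}) gives
$\Var Y_n\le4M$ for all $n$. But $Y_n$ counts the points of the sine process
in an interval of length $n$, so its variance is unbounded. This
contradiction shows that $\sigma(R)\to\infty$.
\end{proof}

\section{Local limits and Gibbs measures}

We can now pass from a prescribed site to a prescribed label.

\begin{proposition}\label{palm}
Let $v=(s,j)$ satisfy \eqref{regime}, let $u_0$ be a regular critical point
for the parameter $a$, and let $\eps i\to\kappa+d_-$. Then
$\eps\lambda_i^{(v)}\to a+\kappa$ in probability. On any fixed path starting
at $v$, the process seen from the particle $p_i^{(v)}$ converges to the
process \eqref{K} conditioned to have a particle at the origin. For each
$n$, the array
\[
\bigl(\lambda_{i+k}^{(s+k,\,j-t)}-\lambda_i^{(s,j)}\bigr)_{0\le k,t\le n}
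\]
converges in law to the array of Definition~\ref{Pdef}.
\end{proposition}

\begin{proof}
The critical point $u_0$ is simple. So it persists and stays regular when
$a$ is varied slightly, and $d\kappa/da=-\arg u_0/\pi<0$. Apply
Proposition~\ref{bulk} and the upper bound of Lemma~\ref{variance} at
parameters slightly above and below $a$. Since $p_i\ge p$ if and only if
$H(v,p)\ge i$, we obtain $\eps p_i\to a-d_-$ in probability. This is the
first assertion.

For $\delta>0$ let
\[
I_\delta=\{p:\Prob(p_i\ge p)\ge\delta,\ \Prob(p_i\le p)\ge\delta\}.
\]
Then $\Prob(p_i\notin I_\delta)\le2\delta$, and every sequence
$p\in I_\delta$ satisfies \eqref{regime}. For such $p$, both
$\Prob(H(v,p)\ge i)$ and $\Prob(H(v,p)\le i)$ are at least $\delta$. By
Lemma~\ref{variance} and Propositions \ref{decouple} and \ref{bulk}, the
pattern around $(v,p)$ given $H(v,p)=i$ converges to the pattern of the
process \eqref{K}. The convergence is uniform in $p\in I_\delta$, because it
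holds along every sequence.

The event $\{p_i=p\}$ is the intersection of $\{H(v,p)=i\}$ with the event
that $(v,p)$ is occupied. The latter is determined by the pattern and has
limiting probability $\theta_0/\pi>0$. Conditioning on it, averaging over
$p$ and letting $\delta\to0$ proves the second assertion.

Finally, take the path with $n$ horizontal steps followed by $n$ vertical
steps. The array in question is obtained from finitely many particles on
this path by finitely many applications of \eqref{rule}. The coins are
independent of the path, and their means tend to $b/(1+b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $s=i-1$ and $j=c-i$. Then $\kappa+d_-=x$ and $a+\kappa=h$. By
Theorem~\ref{cross},
\[
\lambda_{i+k}^{(s+k,\,j-t)}=\Pi_{i+k,\,c+k-t}.
\]
Proposition~\ref{palm} gives $\eps\Pi_{i,c}\to h$ and the convergence of the
increments on these parallelograms. The limit is unchanged when $(i,c)$ is
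moved by a bounded amount, and every finite set of cells lies in such a
parallelogram. So the limits are the marginals of one translation invariant
law, which is $\mathsf P_{b,\omega}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
We first realize every pair $(b,\omega)$ in a growth diagram. Take $d>0$
and put $\nu=d+1$, $\beta=be^d$ and $u_0=\omega e^d$. By \eqref{S},
\[
u_0S'(u_0)=\log\frac{1-e^{-1}\omega}{1-\omega}
+\log\frac{1-e^{-\nu}/u_0}{1-1/u_0}+\frac{(\nu-x)\,b}{\omega+b}-a .
\]
The first term has positive imaginary part. The second tends to zero as
$d\to\infty$, and $\Im\frac b{\omega+b}<0$. So for large $d$ we can choose
$x\in(0,\nu)$ and $a\in\mathbb R$ with $S'(u_0)=0$. This critical point is
regular by Lemma~\ref{contours}. Propositions \ref{bulk} and \ref{palm} now
show that the process \eqref{K} exists. As in the preceding proof, they
also show that $\mathsf P_{b,\omega}$ exists and is translation invariant.

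This measure is a local limit of the cross-sections of
Proposition~\ref{shift}. Given its boundary, a rectangle has finitely many
fillings, and their relative weights converge to those of a $b$-Gibbs
measure. Hence $\mathsf P_{b,\omega}$ is $b$-Gibbs.

Next we compute the slope. Along a horizontal or vertical line, the process
\eqref{K} is an ergodic lozenge measure by Theorem~\ref{known}(b). Its
height function is almost surely linear to leading order. The rates are
$-\theta_0/\pi$ in $p$, $\theta_1/\pi$ in $t$, and
$-(\theta_0-\theta_2)/\pi$ in $s$. This remains true after conditioning on a
particle at the origin. Following the label $0$ along the horizontal line,
and the label $k$ at $s=k$ along the vertical line, we obtain almost surely
\[
\frac{\Pi_{0,-t}-\Pi_{0,0}}t\to\frac{\theta_1}{\theta_0},\qquad
\frac{\Pi_{0,0}-\Pi_{k,k}}k\to\frac{\pi-\theta_2}{\theta_0}.
\]
The increments are nonnegative, so by the ergodic theorem almost every
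ergodic component of $\mathsf P_{b,\omega}$ has the slope \eqref{slope}.
This slope lies in $(0,\infty)^2$, since $\theta_1$ and $\theta_2$ are two
angles of the triangle $(-b,1,\omega)$.

The $b$-Gibbs measures are the gradient Gibbs measures of the following
potentials. Both are $+\infty$ for $\eta<0$, and for $\eta\ge0$ they equal
\begin{align*}
&\eta&&\text{for }\eta=\Pi_{i,c}-\Pi_{i,c+1},\\
&\eta+\log(1+b)\one[\eta=0]&&\text{for }\eta=\Pi_{i,c}-\Pi_{i+1,c}.
\end{align*}
The linear terms do not change the conditional laws. Both potentials are
convex because $b>0$, and a finite slope implies finite specific free
energy. By Theorem~\ref{known}(a), each slope in $(0,\infty)^2$ carries
exactly one ergodic $b$-Gibbs measure. The ergodic components of
$\mathsf P_{b,\omega}$ are $b$-Gibbs and have the same slope, so they
coincide. Hence $\mathsf P_{b,\omega}$ is ergodic.

It remains to show that \eqref{slope} takes every value in $(0,\infty)^2$.
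Fix its first coordinate $\sigma>0$. Let $\omega$ be the apex of the
triangle over $[0,1]$ with base angles $\theta_0$ and
$\theta_1=\sigma\theta_0$. As $\theta_0\to0$, the second coordinate tends
to $\infty$, since $\theta_2<\theta_0$. As $\theta_0\to\pi/(1+\sigma)$, we
have $\omega\to\infty$ and $\theta_2-\theta_0\to0$, so the second coordinate
tends to $0$. By continuity it takes every positive value.
\end{proof}

\section{Conclusion}

We have realized the $K$-theoretic melting crystal as a diagonal
cross-section of a growth diagram of Schur processes. This gave its local
limit throughout the liquid region. It also gave all ergodic Gibbs measures
of nondegenerate slope for the five-vertex model with $r>1$. The
interaction enters through the vertical steps and through the choice of
cross-section. The angle $\theta_0$ appears in the denominators because the
free-fermion process is observed from a labelled particle.

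Two cases are not covered. For $\beta<0$ the coins of \eqref{rule} have no
probabilistic meaning, and the potential in the last proof is not convex.
For a box of finite height, the bound on $\Pi_{1,1}$ conditions the growth
diagram, and the kernel \eqref{KN} no longer applies. Theorem~\ref{class}
identifies the candidates for the local limits in that box and in other
domains, but proving convergence there remains open.

\end{document}
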